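# Oh's conjecture in $\mathbb C^2$: product tori minimize area in their Hamiltonian isotopy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every product of two round circles in $\mathbb C^2$ has the least area in its Hamiltonian isotopy class, and is the only minimizer up to unitary motions. This settles Oh's 1993 conjecture in complex dimension two. It follows from a sharp inequality between the area of any embedded Lagrangian torus and the least area of a holomorphic disc that it bounds. The proof constructs special Lagrangian surfaces with free boundary on the torus, by solving an obstacle problem in filtered Floer homology.

## 1. Results

The torus $T(a,b)=\{\pi|z_1|^2=a,\ \pi|z_2|^2=b\}$ has area $4\pi\sqrt{ab}$. Oh [Oh1] proved that product tori in $\mathbb C^n$ are stable under Hamiltonian deformations, and conjectured that they minimize volume in their Hamiltonian isotopy classes. For $n\ge3$ this fails for almost all radii (Viterbo [V2], Iriyeh–Ono [IO]). For $n=2$ the following was known.

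* Viterbo [V2] gave a positive, non-sharp lower bound for the area.
* For the Clifford torus $T(a,a)$, Anciaux [A] proved the conjectured bound for Hamiltonian stationary competitors. Evans–Lotay–Schulze [ELS] proved it for deformations inside the three-sphere.
* Lee and Yeon [LY] recently proved the Lagrangian Willmore conjecture. By work of Minicozzi [M], this gives the bound for $T(a,a)$ provided that a smooth minimizer exists. They note that this existence question is open.

We prove the conjecture for all $a,b$, with no restriction on the competitor.

**Theorem A.** *For every Hamiltonian diffeomorphism $\phi$ of $\mathbb C^2$,*
$$\operatorname{Area}\phi(T(a,b))\ge4\pi\sqrt{ab}.$$
*Equality holds only if $\phi(T(a,b))$ is the image of $T(a,b)$ under a unitary map and a translation.*

Write $z=x+ip$, $\lambda=p\cdot dx$, $\omega=-d\lambda$ and $\Omega=dz_1\wedge dz_2$. On an oriented embedded Lagrangian torus $L$ we have $\Omega=e^{i\beta}dA$, where $\beta$ is the Lagrangian angle. The map $\beta_*:\pi_1(L)\to\pi_1(S^1)$ is onto [V1, P]. Let $\mu(L)$ be the absolute value of the period of $\lambda$ on a generator of $\ker\beta_*$.

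Let $\hbar(L)$ be Chekanov's invariant. It is the supremum, over compatible almost complex structures $J$ that are standard at infinity, of the least symplectic area of a nonconstant $J$-holomorphic disc with boundary on $L$.

**Theorem B.** *Every smooth embedded Lagrangian torus $L\subset\mathbb C^2$ satisfies*
$$\operatorname{Area}(L)\ \ge\ 4\pi\sqrt{\hbar(L)\bigl(\hbar(L)+\mu(L)\bigr)} .$$

Both $\hbar$ and $\mu$ are Hamiltonian invariants. For $T(a,b)$ we have $\mu=|a-b|$. We also have $\hbar\ge\min(a,b)$, because holomorphic discs are pairs of Blaschke products. So Theorem B implies the inequality in Theorem A. We make no claim about Oh's conjecture in $\mathbb{CP}^n$.

**Method and credit.** Our construction has a parallel in Gaia's idea [G] that Hamiltonian variations alone, combined with a Legendrian boundary condition, can force a free boundary Lagrangian surface to be special Lagrangian. We need no theorem from [G].

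For each $c<\hbar(L)$ we stretch a multivalued membrane between the front of the Legendrian lift of $L$ and its translate by $c$. Only the potentials of the sheets are varied. Where the membrane is free it is harmonic, so its gradient graph is special Lagrangian. The level curves of its velocity with respect to $c$ have action $\pm\mu$. The isoperimetric inequality for these curves limits how long $c$ can run.

The convex body of §6, and its combination with the isoperimetric inequality for loops, appear in [LY] for the level sets of $\beta$. Our surfaces are weak analogues of the special Lagrangian cylinders of Solomon–Yuval [SY]. Minimizing energy over filtrations is in the spirit of Gromov–Schoen [GS]. Lemmas 4 and 7 adapt the classical arguments of Harder–Narasimhan and Lewy–Stampacchia.

## 2. Preparing the torus

Fix $0<a<\hbar(L)$. We must show that $\operatorname{Area}(L)\ge4\pi\sqrt{a(a+\mu)}$. By Gromov compactness, the condition $a<\hbar$ survives $C^\infty$-small Lagrangian perturbations. Area and $\mu$ are continuous, so we may perturb $L$. First arrange:

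**(G1)** The period map of $\lambda$ is injective on $\pi_1(L)$. In particular $\mu>0$.

Let $N\to L$ be the cylindrical cover associated with $\ker\beta_*$. On $N$, the angle $\beta$ is a proper real function, and $\lambda=df$ with $f:N\to\mathbb R/\mu\mathbb Z$. Put $\Lambda=\{-3\pi\le\beta\le\theta_0\}\subset N$, where $\theta_0>3\pi$ is a regular value. Let $\Sigma\subset\Lambda$ be the critical set of $x$. The map $(x,f)$ is the *front*. The set of critical values of $x|_L$ is the *caustic*.

A generic front in three-space has only cuspidal edges, swallowtails and transverse intersections, and this condition is open on compact sets [AGV]. By (G1), distinct points of $N$ with the same front image lie over distinct points of $L$, so they can be perturbed independently. A Hamiltonian perturbation therefore gives:

**(G2)** The map $x|_L$ has finite fibres and $\dim\Sigma\le1$. Only finitely many pairs of distinct points in $\Sigma\times\Lambda$ have the same front image.

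We may also take $L$ real analytic. To do so, approximate the embedding analytically and correct it by an analytic Moser flow, keeping the periods fixed.

At a regular point of $x$, regard $f$ as a function of $x$. Let $\Theta\in(-\pi,\pi)$ be the sum of the arctangents of the eigenvalues of $D^2f$. It is an argument of
$$\det(I+iD^2f)=1-\det D^2f+i\Delta f,$$
so it has the sign of $\Delta f$. The *degree* of the point is the integer
$$j=(\Theta-\beta)/\pi. \tag{1}$$
The projection $x$ has orientation sign $(-1)^j$ there.

We now flatten the singularities of the front at a small cost in area.

**Lemma 1.** *For each $\eta>0$ there is a $C^2$ function $h(x,t)$ with $h(x,t+\mu)=h(x,t)+\mu$, $h_t\ge0$ and $|h-t|<\eta$, such that:*

1. *$h_t=0$ near the front image of $\Sigma$.*
2. *The map $u=x+i\bigl(h_x(x,f)+h_t(x,f)\,p\bigr):\Lambda\to\mathbb C^2$ equals $x+ip$ outside a set $O$ with $\operatorname{Area}(O)+\operatorname{Area}(u|_O)<\eta$.*

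*Proof.* Choose a compactly supported, piecewise polynomial $C^2$ function $b$ with $b(\tau)=\tau$ near $0$ and $|b'|\le1$. We compose maps of the form
$$t\mapsto t-\varepsilon^2\chi(x)\,b\bigl((t-\psi(x))/\varepsilon^2\bigr),$$
extended periodically. Here $0\le\chi\le1$ is a cutoff that equals $1$ near a point or an arc, is supported within $O(\varepsilon)$ of it, and has $|\nabla\chi|=O(1/\varepsilon)$. Such a map is nondecreasing in $t$. It changes $p$ to
$$p-\chi b'\,(p-\nabla\psi)+O(\varepsilon).$$

Choose a finite set $\Sigma_0\subset\Sigma$ containing the points of $\Sigma$ that occur in the pairs of (G2). Enlarge it so that $\Sigma\setminus\Sigma_0$ consists of analytic arcs embedded by $x$.

Let $h_1$ be the above map at the front images of $\Sigma_0$, with $\psi$ constant. As $\varepsilon\to0$, the affected part of $\Lambda$ shrinks to a finite set, and its new image accumulates on finitely many segments.

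Once $h_1$ is fixed, finitely many compact arcs of $\Sigma$ remain to be treated, and their front images are disjoint. Along each arc choose an analytic $\psi$ with $\psi=f$ and $\nabla\psi=p$; this is possible because $df=p\cdot dx$. Let $h_2$ be the resulting map, with a new parameter $\varepsilon$, and put $h(x,t)=h_1(x,h_2(x,t))$. Assertion 1 holds for small $\varepsilon$. The newly affected set and its image accumulate on finitely many arcs.

At both stages take cutoffs that are piecewise polynomial in analytic coordinates. The families of maps are then definable in $\mathbb R_{\rm an}$. By uniform finiteness [vdD], their projections to each coordinate two-plane have a.e. bounded multiplicity, uniformly in $\varepsilon$. The measures of these projections tend to zero, and hence so do the areas. ∎

Note that $u^*\lambda=d\,[h(x,f)]$. Thus $u$ is Lagrangian and has the same period $\mu$.

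## 3. Floer homology in short windows

Choose $a<a_0<\hbar(L)$, and a structure $J$ with no nonconstant disc of area at most $a_0$. Take $2\eta<a_0-a$. Let $\hat L$ be the universal cover, on which $f$ is real valued, and let $\hat\Lambda$ be the preimage of $\Lambda$.

Suppose $L$ is transverse to the fibre $\Pi_x=x+i\mathbb R^2$. Let $C$ be the $\mathbb F_2$-vector space spanned by the points of $\hat L$ over $x$, with grading $j$ and action $f$. Count rigid holomorphic strips of area less than $a_0$, for a generic small perturbation of $J$. This gives an operator $d$ that lowers $j$ by one and strictly lowers $f$. The sign in (1) can be checked at a fold: a small strip joins the two sheets, and the upper sheet has the larger degree.

No disc can bubble off below area $a_0$. So for $0<t-s<a_0$, the generators with action in $(s,t)$ form a complex, which is finite dimensional in each degree. Denote its homology by $H_j(x;s,t)$. For $s\le s'$ and $t\le t'$ there are *shift maps*, which send a generator to itself if it lies in the new window and to zero otherwise.

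We use two standard facts from Floer theory below the bubbling threshold [F, C, Oh2]. Allow small Hamiltonian deformations of $L$ as additional parameters. Call the parameters *$j$-regular* if no point over $x$ with $|\beta+j\pi|\le2\pi$ has action $s$ or $t$. By (1), these points include all generators of degrees $j-1,j,j+1$.

**(F1) Invariance.** The groups $H_j$ extend to a local system on all $j$-regular parameters, transverse or not, independently of the perturbation of $J$. Transport commutes with shift maps and deck transformations. When only $s,t$ increase, transport is the shift map.

**(F2) Local constancy.** Near a transverse $x$, with $J$ regular, any finite set of entries of $d$ is constant. Transport there is induced by the identification of generators.

Fact (F1) is the usual continuation argument. A small deformation changes actions by little, and small shift maps are isomorphisms at regular parameters. Fact (F2) follows from compactness and the implicit function theorem.

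We now measure actions by $h(x,f)$. For $0<t-s<a$ set
$$M(x;s,t)=H_0(x;\tilde s,\tilde t),\qquad h(x,\tilde s)=s,\quad h(x,\tilde t)=t.$$
This is well defined when $s,t$ avoid the values of $h(x,f)$ on $\{|\beta|\le2\pi\}$. Exceptional endpoints are omitted throughout.

### Charts

Fix $x_0$, and take small disjoint discs in $L$ about the points of $L\cap\Pi_{x_0}$. Call their lifts to $\hat L$ *pieces*. A piece $\alpha$ has a centre $z_\alpha$, and is *degenerate* if $x$ is critical there.

If $z_\alpha\in\hat\Lambda$, then $h(x,f)=\varphi_\alpha(x)$ on the piece, for a $C^2$ function $\varphi_\alpha$ defined near $x_0$. For a degenerate piece this follows from Lemma 1, with $\varphi_\alpha(x)=h(x,f(z_\alpha))$, and it remains true after a small perturbation.

Make a small Hamiltonian perturbation inside the degenerate discs, so that the torus becomes transverse to $\Pi_{x_0}$. Over a small disc $U\ni x_0$ we obtain fixed generators $e$ and a fixed differential in degrees $1,0,-1$. Each generator has a $C^2$ weight $\varphi_e=\varphi_\alpha$, and $d$ does not increase weights. By (F1) and (F2),
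$$M(x;s,t)=H_0\bigl(\operatorname{span}\{e:s<\varphi_e(x)<t\}\bigr)\qquad(x\in U).$$
We call this description a *chart*. Off the caustic no perturbation is needed, and we call the chart *plain*. In all sufficiently small charts, $|\nabla\varphi_e|\le K_0:=1+\sup|u|$.

**Lemma 2.** *Let $x,x'$ be close, and let $s'-s$ and $t'-t$ exceed $K_0|x-x'|$. Then the identification of generators gives a map $M(x;s,t)\to M(x';s',t')$ that is independent of the chart.*

*Proof.* Along the segment joining the two triples, each endpoint of the window can only cross weights upwards. So the identification is a chain map. Near each of the finitely many crossings, modify the path so that it crosses with $x$ fixed. The map is then a composition of transports and shift maps. ∎

These maps commute with each other and with shift maps, as one sees in a chart.

### Obstacles

Write $y=(x,c)$ with $0<c<a$, and put $M_c(x,t)=M(x;t,t+c)$. Near a given $(y,t)$, truncate a chart to a fixed, slightly larger window. Let $V$ be its degree zero part. An *upper obstacle* is a pair $(v,\varphi)$ with $v\in V$, and a *lower obstacle* is a pair $(\xi,\varphi)$ with $\xi\in V^*$, taken from the following table. Here $e^*$ denotes the dual basis.

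| | unshifted | shifted |
|---|---|---|
| upper | $(e,\ \varphi_e)$, $\deg e=0$ | $(de,\ \varphi_e-c)$, $\deg e=1$ |
| lower | $(e^*\circ d,\ \varphi_e)$, $\deg e=-1$ | $(e^*,\ \varphi_e-c)$, $\deg e=0$ |

Then $M_c(x,t)=Z/B$, where
$$B=\operatorname{span}\{v:\varphi(y)<t\},\qquad Z=\bigcap_{\varphi(y)>t}\ker\xi .$$
Since $d^2=0$ and $d$ does not increase weights, any upper obstacle $(v,\varphi)$ and lower obstacle $(\xi,\varphi')$ satisfy
$$\xi(v)\ne0\ \Longrightarrow\ \varphi\ge\varphi'. \tag{2}$$

We need to compare a chart on $U$, marked by primes, with a plain chart at a point $x\in U$ off the caustic. Let $n'_{\alpha j}$ and $n_{\alpha j}(x)$ count their generators of degree $j$ in the piece $\alpha$. Put
$$\delta_\alpha^\pm(x)=\sum_{\pm j\ge1}(-1)^j(n_{\alpha j}-n'_{\alpha j}).$$
Invariance of the local intersection number gives
$$n_{\alpha0}-n'_{\alpha0}=-\delta^+_\alpha-\delta^-_\alpha. \tag{3}$$
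Together with (1), it also shows that $\delta^-_\alpha=0$ unless $\beta(z_\alpha)\in[0,\pi]$, and $\delta^+_\alpha=0$ unless $\beta(z_\alpha)\in[-\pi,0]$.

**Lemma 3.** *If the chart is chosen small enough, the jumps of $t\mapsto\dim B-\dim B'$ are $-\delta_\alpha^-$ at $\varphi_\alpha(x)$ and $-\delta^+_\alpha$ at $\varphi_\alpha(x)-c$, summed over $\alpha$.*

*Proof.* Let $r(s,t)$ be the rank of $d:C_1\to C_0$ in a window. Then $\dim B$ equals $r(t,t+c)$ plus the number of generators of $V$ with weight below $t$. By (3), it suffices to show
$$r(s,t)-r'(s,t)=-\sum_{s<\varphi_\alpha(x)<t}\delta_\alpha^+. \tag{4}$$
We work with the original actions $f$. For $s<m<t$, linear algebra gives
$$r(s,t)-r(s,m)-r(m,t)=\dim\ker\bigl(H_0(s,m)\to H_0(s,t)\bigr).$$
So by (F1), $r-r'$ is additive when a window is cut at a value that stays regular during the perturbation.

Let $t_1$ be the action of a degenerate centre in $\hat\Lambda$. There are finitely many such values modulo $\mu$. By (G1), only finitely many centres have action $t_1$. Choose $n$ so that they all satisfy $|\beta|<(n-2)\pi$.

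Choose a short closed interval $I_1$ about $t_1$ on which $h(x,\cdot)$ is constant for $x$ near $x_0$. We require that it contain the action of no other centre with $|\beta|\le(n+3)\pi$. For a small chart, this window stays $j$-regular for $|j|\le n$. In it,
$$r=\sum_{j=1}^n(-1)^{j-1}(\dim C_j-\dim H_j),$$
and likewise for $r'$. Hence $r-r'=-\sum\delta_\alpha^+$, summed over the centres of action $t_1$.

Each such interval lies wholly inside or wholly outside the window in (4). Cut the rest of that window into intervals containing at most one action value in degrees $-1,0,1$. On these $r=r'=0$, because $d$ strictly lowers action. This proves (4). ∎

## 4. The variational problem

Fix $c$ and $K\ge K_0$. A *$K$-subfamily* is a choice of subspaces $E(x,t)\subset M_c(x,t)$, for a.e. $(x,t)$, with two properties:

* It is invariant under the deck transformation $t\mapsto t+\mu$.
* It is preserved by the maps of Lemma 2 whenever $t'-t>K|x-x'|$.

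In a chart, let $\hat E$ be the preimage of $E$, so that $B\subset\hat E\subset Z$. For each of the finitely many $v\in V$, the set where $v\in\hat E$ is locally, up to a null set, the region above a $K$-Lipschitz graph.

The jumps of $t\mapsto\dim\hat E(x,t)$, counted with multiplicity, are the *sheets* $f_k(x)$ of $E$. When ordered locally, they are $K$-Lipschitz. Since $\dim\hat E=\dim E+\dim B$, Lemma 3 describes how the sheets depend on the chart.

In a plain chart, the number of sheets modulo $\mu$ equals the number of degree zero generators modulo $\mu$, because $\dim E$ and $r(t,t+c)$ are periodic. This number is bounded, and vanishes for large $|x|$. Using plain charts and summing modulo $\mu$, define
$$D(E)=\frac12\int_{\mathbb R^2}\sum_k|\nabla f_k|^2\,dx .$$
The symbol $\nabla$ always refers to $x$. We repeatedly use the fact that derivatives of two functions agree a.e. on the set where the functions agree.

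**Lemma 4.** *There are $K_0$-subfamilies $E_c$, $0<c<a$, that minimize $D$ among $K$-subfamilies for every $K\ge K_0$. Shift maps and the maps of Lemma 2 carry them into one another.*

*Proof.* Fix $K$. Apply Arzelà–Ascoli to the Lipschitz graphs above. Any sequence of $K$-subfamilies then has a convergent subsequence whose sheets converge locally uniformly, and $D$ is lower semicontinuous along it. So minimizers exist. Among them choose $E_c^K$ with the least value of $\iint\dim E$ over one period.

Fix a displacement of $(x,t,c)$ given by a shift map or by Lemma 2. It defines a morphism $T$ from $M_c$ to a translate of some $M_{c'}$. Let $E=E_c^K$, and let $E'$ be the corresponding translate of $E^K_{c'}$. Both $E\cap T^{-1}E'$ and $TE+E'$ are $K$-subfamilies, and pointwise
$$\dim(E\cap T^{-1}E')+\dim(TE+E')=\dim E+\dim E'.$$
The two pairs thus have the same combined sheets, so
$$D(E\cap T^{-1}E')+D(TE+E')=D(E)+D(E').$$
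Hence $E\cap T^{-1}E'$ is also a minimizer. By the choice of $E$ it equals $E$, that is, $TE\subset E'$.

In particular $E^K_c$ is a $K_0$-subfamily, so the minimum does not depend on $K$. Take $E_c=E_c^{K_0}$. ∎

From now on, $f_k(x,c)$ denotes the sheets of $E_c$. Consider the shifts
$$(t,t+c)\to(t,t+c+\varepsilon)\to(t+\varepsilon,t+c+\varepsilon).$$
They show that each Lipschitz graph above is nonincreasing and $1$-Lipschitz in $c$. Thus
$$g_k:=-\partial_cf_k\in[0,1]\quad\text{a.e.}$$

### Local form

Around any $(y_0,t_0)$ choose a *box* $\mathcal U\times I$, where $\mathcal U=U\times(c_1,c_2)$ and $|I|<\mu$, such that no sheet or obstacle comes near $\partial I$. Replace $V$ by the quotient of $\hat E$ at the top of the box by $\hat E$ at the bottom. The obstacles with values in $I$ descend to this quotient and still satisfy (2). Discard those whose vector or covector becomes zero.

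In the box, $\hat E=\{v:\nu(y,v)<t\}$ for a *filtration* $\nu$ that is Lipschitz in $y$. This means that $\nu(0)=-\infty$, that $\nu(v)\in I$ for $v\neq0$, and that $\nu(v+v')\le\max(\nu(v),\nu(v'))$. Put
$$\nu^*(\xi)=\min\{\nu(v):\xi(v)\ne0\},\qquad |D\nu|^2=\sum_k|\nabla f_k|^2.$$
The condition $B\subset\hat E\subset Z$ says that $\nu(v)\le\varphi$ for upper obstacles and $\nu^*(\xi)\ge\varphi$ for lower obstacles.

By Lemma 3, a change of chart changes the energy density by a term independent of $E$. After summing over a period, this term is also independent of $c$. So in every chart, $\nu(\cdot,c)$ minimizes energy under these constraints, for its boundary values.

**Lemma 5.** *Fix $c$. Let $\tilde\nu$ be any Lipschitz filtration equal to $\nu$ outside a compact subset of $U$. Then*
$$\frac12\int|D\nu|^2\le\frac12\int|D\tilde\nu|^2+\sum_{\rm upper}\int(\Delta\varphi)_+\bigl(\tilde\nu(v)-\varphi\bigr)_++\sum_{\rm lower}\int(-\Delta\varphi)_+\bigl(\varphi-\tilde\nu^*(\xi)\bigr)_+ .$$

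*Proof.* We enforce the constraints one at a time.

For $(v,\varphi)$, adjoin $v$ to the subspace $\{\tilde\nu<t\}$ whenever $t>\varphi$. The sheets consist of $\tilde\nu(v)$ and the sheets of the quotient filtration on $V/\langle v\rangle$. The latter do not change, and the former becomes $\min(\tilde\nu(v),\varphi)$. With $z=(\tilde\nu(v)-\varphi)_+$, the energy changes by
$$\int\bigl(-\nabla\varphi\cdot\nabla z-\tfrac12|\nabla z|^2\bigr)\le\int z\,\Delta\varphi .$$

For $(\xi,\varphi)$, intersect $\{\tilde\nu<t\}$ with $\ker\xi$ whenever $t\le\varphi$. The sheets of $\ker\xi$ do not change, and the remaining sheet $\tilde\nu^*(\xi)$ becomes $\max(\tilde\nu^*(\xi),\varphi)$. The same computation applies with the opposite sign.

By (2), neither operation increases the violation of another constraint. The final filtration is therefore a competitor, and the inequality follows. ∎

## 5. Regularity and convexity

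Any two filtrations $\nu^\pm$ have a common adapted basis $(e_k)$, that is, one in which the value on a sum of basis vectors is the maximum of their values. The multiset of pairs $(\nu^+(e_k),\nu^-(e_k))$ does not depend on this basis. Given $\varepsilon>0$, write
$$\nu^\pm(e_k)=m_k\pm\varepsilon q_k .$$
The *midpoint* $\nu^0$ is the filtration with the same adapted basis and values $m_k$. It is independent of the basis, since
$$\{\nu^0<t\}=\sum_{r\in\mathbb R}\{\nu^-<t+r\}\cap\{\nu^+<t-r\}. \tag{5}$$
From the definition,
$$2\nu^0(v)\le\nu^+(v)+\nu^-(v),\qquad 2(\nu^0)^*(\xi)\ge(\nu^+)^*(\xi)+(\nu^-)^*(\xi). \tag{6}$$

Suppose $\nu^\pm$ are Lipschitz in $y$. There are finitely many bases, and each is adapted to both filtrations on a closed set. Hence $\nu^0$ is Lipschitz, and so is the increasing rearrangement of $(\tau m_k+q_k)_k$ for each real $\tau$. Computing on these closed sets gives, a.e.,
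$$|D\nu^+|^2+|D\nu^-|^2-2|D\nu^0|^2=2\varepsilon^2\sum|\nabla q_k|^2, \tag{7}$$
$$|D\nu^+|^2-|D\nu^-|^2=4\varepsilon\sum\nabla m_k\cdot\nabla q_k . \tag{8}$$

We use three facts about Almgren's multivalued maps [DS1, DS2].

* A multivalued map is $W^{1,2}$ if the increasing rearrangements of its linear projections are $W^{1,2}$. This follows from Almgren's bi-Lipschitz embedding.
* Such a map is approximately differentiable a.e. and obeys the chain rule.
* On a planar domain, its graph is an integer rectifiable current with no interior boundary.

The last fact holds for Lipschitz maps. It extends to $W^{1,2}$ because there are $O(n)$-Lipschitz approximations that agree with the map off sets of measure $o(n^{-2})$, so their graphs converge in mass.

**Proposition 6.** *In each box, for a.e. $c$, the multivalued map $x\mapsto\{(f_k,\nabla f_k,g_k)\}_k$ is $W^{1,2}_{\rm loc}$. The approximate differentials $D^2f_k$ are symmetric.*

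*Proof.* Let $X$ be a smooth compactly supported vector field on $\mathcal U$. Put $\nu^\pm(y)=\nu(y\pm\varepsilon X(y))$. After a change of variables, $\iint|D\nu^+|^2\,dx\,dc$ is a smooth function of $\varepsilon$. Therefore
$$\iint\bigl(|D\nu^+|^2+|D\nu^-|^2\bigr)=2\iint|D\nu|^2+O(\varepsilon^2).$$
The obstacles are $C^2$, so by (6) the midpoint violates the constraints by $O(\varepsilon^2)$. Lemma 5 and (7) now give
$$\iint\sum|\nabla q_k|^2\le C, \tag{9}$$
with $C$ independent of $\varepsilon$.

Work in an open set where $X$ is constant. Consider the set of $y$ where a given basis is adapted to $\nu(y)$. Outside a subset whose measure tends to zero, this basis is also adapted to $\nu(y\pm\varepsilon X)$. By Rademacher's theorem, the rearrangement of $(\tau m_k+q_k)$ therefore converges in measure to that of $(\tau f_k+\partial_Xf_k)$. It is uniformly bounded, and by (9) its $x$-gradient is bounded in $L^2$.

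So the limit is $W^{1,2}$ in $x$ for a.e. $c$. Moreover, for cutoffs $\chi\ge0$,
$$\iint\chi\sum|\nabla(\tau f_k+\partial_Xf_k)|^2\le\liminf_{\varepsilon\to0}\iint\chi\sum|\nabla(\tau m_k+q_k)|^2 . \tag{10}$$
Every linear projection of $(f_k,\nabla f_k,g_k)$ has the form $\tau f_k+\partial_Xf_k$, and Almgren's embedding uses finitely many projections. This proves the first assertion.

For smooth $\zeta$, the field $\sum\zeta'(f_k)\nabla f_k$ is a gradient. Hence $\sum\zeta'(f_k)\operatorname{curl}\nabla f_k=0$ a.e. Coinciding sheets have the same derivatives a.e., and $\zeta$ is arbitrary. So each curl vanishes. ∎

**Lemma 7.** *For a.e. $(x,c)$, the sheets with $\Delta f_k>0$ can be assigned injectively to upper obstacles $\varphi$ that have the same two-jet in $x$ and satisfy $g_k=-\partial_c\varphi$. The same holds for sheets with $\Delta f_k<0$ and lower obstacles. In particular, $\Delta f_k=0$ a.e. where $0<g_k<1$.*

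*Proof.* Let $\zeta\ge0$ be smooth with compact support in $U\times I$. For small $\varepsilon>0$, the map $t\mapsto t+\varepsilon\zeta(x,t)$ is increasing. So $\tilde\nu=\nu+\varepsilon\zeta(x,\nu)$ is a filtration. It satisfies the lower constraints, and violates an upper constraint by at most $\varepsilon\zeta(x,\varphi)$.

Apply Lemma 5, divide by $\varepsilon$, let $\varepsilon\to0$, and integrate by parts using Proposition 6. This gives
$$\int\sum_k\zeta(x,f_k)\,\Delta f_k\le\int\sum_{\rm upper}\zeta(x,\varphi)\,(\Delta\varphi)_+ .$$
So for a.e. $x$ and every $t$,
$$\sum_{f_k=t}\Delta f_k\le\sum_{\varphi=t}(\Delta\varphi)_+ .$$
Coinciding sheets and obstacles have the same derivatives a.e. When their common Laplacian is positive, this inequality compares their numbers, which gives the assignment. For lower obstacles use $-\zeta$. ∎

Define the *flux* and the *capacity*, summing modulo $\mu$:
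$$\Phi(c)=\int\sum\nabla f_k\cdot\nabla g_k\,dx,\qquad \kappa(c)=\int\sum|\nabla g_k|^2\,dx .$$
The integrands do not depend on the chart, since $g$ is $0$ or $1$ on the extra sheets of Lemma 3. By (9) and (10), both functions are locally integrable.

**Proposition 8.** *We have $-\Phi'\ge\kappa$ as distributions on $(0,a)$.*

*Proof.* Let $\mathcal D(c)=D(E_c)$. We show that $\mathcal D''\ge\kappa$ and $\mathcal D'=-\Phi$.

Near each $y_0$, finitely many boxes with disjoint intervals contain all sheets and obstacles modulo $\mu$. Differences of energy densities do not depend on the chart. So local computations can be added using a partition of unity in $y$. Take $\nu^\pm=\nu(x,c\pm\varepsilon)$.

The obstacles are affine in $c$, so by (6) the midpoint satisfies the constraints at $c$. We check that the local midpoints define a global subfamily $E^0\subset M_c$. Since $0\le\nu^--\nu^+\le2\varepsilon$, generic values $r\in(0,\varepsilon)$ suffice in (5). Thus $E^0(x,t)$ is spanned by the images of those classes in
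$$M(x;\,t-r,\ t+c-\varepsilon+r),\qquad 0<r<\varepsilon,$$
that shift into both $E_{c-\varepsilon}(x,t+r)$ and $E_{c+\varepsilon}(x,t-r)$. This description uses no chart.

Hence $D(E^0)\ge\mathcal D(c)$. Now (7), together with (10) for $\tau=0$ and $X=\partial_c$, gives $\mathcal D''\ge\kappa$.

By (7) and (9), $\sum|\nabla m_k|^2\to\sum|\nabla f_k|^2$ in $L^1_{\rm loc}$. So the terms in $\tau^2$ cancel in (10). Divide by $|\tau|$ and let $\tau\to\pm\infty$, using (9). We obtain
$$\iint\chi\sum\nabla m_k\cdot\nabla q_k\longrightarrow-\iint\chi\sum\nabla f_k\cdot\nabla g_k .$$
With (8), this gives $\mathcal D'=-\Phi$. ∎

## 6. The level curves of $g$

Fix a value $c$ for which Proposition 6 and Lemma 7 hold. In a chart, let $G$ be the graph current of $x\mapsto\{(\nabla f_k,g_k)\}$, taking all sheets modulo $\mu$. It has no interior boundary.

For a.e. $s\in(0,1)$, project the slice $\partial(G\llcorner\{g<s\})$ to $\mathbb C^2$. By Lemma 3, the part of $G$ where $0<g<1$ is independent of the chart. So these slices fit together into a compactly supported integral one-cycle $\Gamma_s$.

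Using plain charts, let $S$ be the sum of the graphs of all the $\nabla f_k$, oriented by $dx_1\wedge dx_2$. Let $S_s$ be its part where $g_k<s$. Both have finite mass, by Lemma 3 and Proposition 6. Let $\gamma$ be the image under $u$ of $\{\beta=\theta_0\}$, oriented as the boundary of $\{\beta\ge\theta_0\}\subset N$. From here on, sets defined by conditions on $j$ or $\beta$ are subsets of $\Lambda$.

**Lemma 9.** *The currents $X_s=S_s+u_\#\{j<0\}$ and $Y=S-u_\#\{j=0\}$ satisfy*
$$\partial X_s=\Gamma_s-\gamma,\qquad \partial Y=0 .$$

*Proof.* Work over the domain of an arbitrary chart, marked by primes. There $\partial S'_s=\Gamma_s$ and $\partial S'=0$. Let $G_\alpha$ be the graph of $\nabla\varphi_\alpha$. By Lemma 3,
$$S_s=S_s'-\sum_\alpha\delta_\alpha^-(x)\,G_\alpha .$$

A piece with $\beta(z_\alpha)\in[0,\pi]$ contributes $\sum_{j<0}(-1)^jn_{\alpha j}(x)\,G_\alpha$ to $u_\#\{j<0\}$. Its total coefficient in $X_s-S'_s$ is therefore the constant $\sum_{j<0}(-1)^jn'_{\alpha j}$, so it contributes no boundary.

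On every other piece, either $j<0$ throughout or $j\ge0$ throughout. These pieces contribute only the boundary $-\gamma$.

In the same way, Lemma 3 and (3) give $Y=S'-\sum_\alpha n'_{\alpha0}G_\alpha$, which has no boundary. ∎

The Hessians are symmetric, so $\omega$ vanishes on $X_s$. The cycle $\{\beta=\theta_0\}$ separates the two ends of $N$, so it represents a generator of $H_1(N)$. Hence
$$|\Gamma_s(\lambda)|=\mu. \tag{11}$$

Let $\sigma=x_1dx_2-p_1dp_2+i(p_1dx_2-p_2dx_1)$, so that $d\sigma=\Omega$. Put
$$w_0=\gamma(\sigma),\qquad w(s)=w_0+X_s(\Omega).$$
Then $w(s)=\Gamma_s(\sigma)$ for a.e. $s$. Define
$$P(\theta)=\int_{\{\beta>\theta\}}\sin(\beta-\theta)\,dA,$$
$$\mathcal C=\bigl\{w\in\mathbb C:\ \operatorname{Im}\bigl(e^{-i\theta}(w-w_0)\bigr)\le P(\theta)+\eta\ \text{ for all }|\theta|\le\pi\bigr\}.$$
The compact convex set $\mathcal C$ does not depend on $c$.

The set $\{|\beta|<\pi\}$ is a fundamental domain for $N\to L$, up to a null set. Since $\Omega$ is exact, Fubini's theorem gives
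$$\int_{-\pi}^\pi P\,d\theta=\int_{\{|\beta|<\pi\}}(1+\cos\beta)\,dA=\operatorname{Area}(L).$$
By Cauchy's perimeter formula,
$$\operatorname{Perimeter}(\mathcal C)\le\operatorname{Area}(L)+2\pi\eta. \tag{12}$$

On a sheet with $\Delta f_k=0$, the number $\Omega_k=\det(I+iD^2f_k)$ is real and positive, and the induced metric is $\Omega_k|dx|^2$. These are the special Lagrangian sheets. Let $A(s)$ be their total area in $\{g_k<s\}$, and $A^+(s)$ their total area in $\{g_k\ge s\}$.

**Lemma 10.** *The difference $w(s)-A(s)$ is independent of $s\in(0,1)$. Moreover $\operatorname{Im}w(s)=\Phi(c)$ and $w(s)\in\mathcal C$.*

*Proof.* Apply Lemma 7 in plain charts, choosing the assignment measurably. The nonharmonic sheets with $g_k<s$ lie on unshifted obstacles. They correspond to two sets, both independent of $s$:

* a set $R_0\subset\{j=0\}$, on which $\Delta\varphi>0$;
* a set $R_{-1}\subset\{j=-1\}$, on which $\Delta\varphi<0$.

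Taking orientations into account,
$$w(s)-w_0=\int_Ru^*\Omega+A(s),\qquad R=(\{j<0\}\setminus R_{-1})\cup R_0. \tag{13}$$
This proves the first assertion. The second follows by slicing:
$$\int_0^1\Gamma_s(\operatorname{Im}\sigma)\,ds=\int\sum dg_k\wedge(\partial_1f_k\,dx_2-\partial_2f_k\,dx_1)=\Phi(c).$$

By (1), outside $O$ and a null set, both $R_0$ and $R_{-1}$ lie in $\{0<\beta<\pi\}$. Hence, there, $\{\beta>\pi\}\subset R\subset\{\beta>0\}$. Fix $\theta\in[0,\pi]$. Among sets satisfying these inclusions, $\{\beta>\theta\}$ maximizes $\int\sin(\beta-\theta)\,dA$. By (13) and Lemma 1,
$$\operatorname{Im}\bigl(e^{-i\theta}(w(s)-w_0)\bigr)\le P(\theta)+\eta-A(s)\sin\theta\le P(\theta)+\eta .$$

The nonharmonic sheets with $g_k\ge s$ lie on shifted obstacles. They correspond to a set $R'_0\subset\{j=0\}$ with $\Delta\varphi<0$ and a set $R'_1\subset\{j=1\}$ with $\Delta\varphi>0$. Since $Y(\Omega)=0$,
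$$w(s)-w_0=\int_{R'}u^*\Omega-A^+(s),\qquad R'=(\{j\le0\}\setminus R_0')\cup R_1' .$$
Outside $O$ and a null set, (1) gives $\{\beta>0\}\subset R'\subset\{\beta>-\pi\}$. For $\theta\in[-\pi,0]$, the same argument gives the upper bound
$$P(\theta)+\eta+A^+(s)\sin\theta\le P(\theta)+\eta.$$
So $w(s)\in\mathcal C$. ∎

## 7. Proof of Theorem B

Every linear combination of $\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ with a unit coefficient vector is the Kähler form of an orthogonal complex structure. By the classical isoperimetric inequality, a loop of length $\ell$ bounds area at most $\ell^2/4\pi$ for any such form. This extends to integral one-cycles by decomposing them into loops.

Let $\ell(s)$ be the mass of $\Gamma_s$. By (11),
$$\rho(w(s))\,\ell(s)^2\ge1,\qquad\text{where }\ \rho(w)=\frac1{4\pi\sqrt{\mu^2+|w|^2}} .$$

The cycles $\Gamma_s$ lie on special Lagrangian sheets, whose metric is $\Omega_k|dx|^2$. The coarea formula and the Cauchy–Schwarz inequality give
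$$
\begin{aligned}
1\le\int_0^1\sqrt{\rho(w(s))}\,\ell(s)\,ds
&\le\int\sum_{\nabla g_k\ne0}|\nabla g_k|\sqrt{\rho(w(g_k))\,\Omega_k}\;dx\\
&\le\kappa(c)^{1/2}\Bigl(\int\sum_{\nabla g_k\ne0}\rho(w(g_k))\,\Omega_k\,dx\Bigr)^{1/2}.
\end{aligned}
$$

Push forward the measure $\sum_{\nabla g_k\ne0}\Omega_k\,dx$ by $g$. The result has no atoms and is at most $dA(s)$. By Lemma 10, $w(s)$ moves monotonically along the chord $\mathcal C\cap\{\operatorname{Im}w=\Phi(c)\}$, with $d\operatorname{Re}w=dA(s)$. So the last integral is at most $Q(\Phi(c))$, where
$$Q(\tau)=\int_{\mathcal C\cap\{\operatorname{Im}w=\tau\}}\rho\;d\operatorname{Re}w .$$

By Proposition 8, $\Phi$ has a nonincreasing representative whose pointwise derivative satisfies $-\Phi'\ge\kappa$ a.e. Therefore
$$1\le-\Phi'(c)\,Q(\Phi(c))\qquad\text{for a.e. }c\in(0,a).$$
Integrating in $c$ gives
$$a\le\int_{\mathbb R}Q=\int_{\mathcal C}\rho .$$

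Put $r=\operatorname{Area}(L)/2\pi+\eta$. By (12) and the planar isoperimetric inequality, $\mathcal C$ has area at most $\pi r^2$. Since $\rho$ is radially decreasing,
$$a\le\int_{|w|<r}\rho=\tfrac12\bigl(\sqrt{\mu^2+r^2}-\mu\bigr).$$
That is, $r^2\ge4a(a+\mu)$. Letting $\eta\to0$ gives $\operatorname{Area}(L)\ge4\pi\sqrt{a(a+\mu)}$. Finally, let the perturbations of §2 tend to zero, and then let $a\uparrow\hbar(L)$. ∎

## 8. The equality case of Theorem A

Let $T=T(a,b)$, and suppose that $L=\phi(T)$ has area $4\pi\sqrt{ab}$. Transport action-angle coordinates from $T$ to $L$ by $\phi$.

For a closed one-form $\alpha$ on $L$, the graph of $\varepsilon\alpha$ is Hamiltonian isotopic to $T(a_\varepsilon,b_\varepsilon)$, where $a_\varepsilon,b_\varepsilon$ depend only on $\varepsilon[\alpha]$. By the inequality just proved, its area minus $4\pi\sqrt{a_\varepsilon b_\varepsilon}$ has a minimum at $\varepsilon=0$. The same holds with $T$ in place of $L$. So the two first variations of area agree. Since the mean curvature vector is $i\nabla\beta$, this says
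$$\int_L\alpha\wedge *d\beta_L=\int_T\phi^*\alpha\wedge *d\beta_T\qquad\text{for all closed }\alpha .$$

Taking $\alpha$ exact shows that $\beta_L$ is harmonic. General $\alpha$ then show that its harmonic conjugate has the same periods as that of $\beta_T$. The forms $d\beta_L$ and $d\beta_T$ also have the same periods, because $L$ and $T$ are Lagrangian isotopic.

Thus the holomorphic forms $d\beta+i*d\beta$ on the two tori have the same periods. Integrating them gives a conformal diffeomorphism $X:T\to L$, homotopic to $\phi|_T$, with $X^*d\beta_L=ds+dt$. Here $s,t$ are the angles on $T$.

The mean curvature equation becomes
$$\frac{X_{ss}}a+\frac{X_{tt}}b=i\Bigl(\frac{X_s}a+\frac{X_t}b\Bigr).$$
A Fourier mode $e^{i(ms+nt)}$ can occur only if $m(m-1)/a+n(n-1)/b=0$, which forces $m,n\in\{0,1\}$. So
$$X=v_0+v_1e^{is}+v_2e^{it}+v_3e^{i(s+t)},\qquad v_0,\dots,v_3\in\mathbb C^2 .$$

Since $X$ is conformal and Lagrangian, the Hermitian product of $X_s$ and $X_t$ vanishes. Its constant term is $|v_3|^2$, and its $e^{i(s-t)}$ coefficient is $\langle v_1,v_2\rangle$. So $v_3=0$ and $\langle v_1,v_2\rangle=0$. The periods of $\lambda$ give $\pi|v_1|^2=a$ and $\pi|v_2|^2=b$. Hence $L$ is a translated unitary image of $T(a,b)$. ∎
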